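\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ts}{\overset{2}{\rightharpoonup}}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Perfect fluids in quasi-crystalline and random media]{Homogenization of the planar Euler and lake equations\\ in quasi-crystalline and random media}
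\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homogenization of a planar perfect fluid with bounded vorticity,
\[
\partial_t(b_\e q_\e)+\Div(q_\e\nabla^\perp\psi_\e)=0,\qquad \Div(b_\e^{-1}\nabla\psi_\e)=b_\e q_\e,
\]
where the depth $b_\e$ oscillates at scale $\e$ and may vanish on impermeable islands of positive volume fraction. This covers the lake equations and the Euler equations in a porous medium. Going beyond the periodic theory, we treat quasi-crystalline media with arbitrary frequencies and, more generally, stationary ergodic media. We prove that $q_\e$ converges strongly, on every bounded time interval, to the solution of an effective Euler system. The result holds for every bounded initial datum if the medium is statistically isotropic, and for a dense $G_\delta$ set of data in general. The main step is an analysis of the cut-and-project two-scale limits of the vorticity flux, which shows that the microstructure can alter the transport of vorticity in at most countably many directions.
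\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A fluid moving through a finely structured environment is expected to obey, at large scales, an effective law in which the environment appears only through a few coefficients. For viscous flows the classical example is Darcy's law. For perfect fluids much less is known. No dissipation smooths the vorticity, so one has to pass to the limit in a transport equation whose velocity and solution may both oscillate.

The outcome depends on the dynamics of the flow at the microscopic scale. In a periodic medium this is a flow on the two-dimensional torus, for which a detailed theory is available. Natural media are seldom periodic, and in this paper we consider quasi-crystalline and random ones.

In the cut-and-project description, a planar quasicrystal is a section of a periodic structure in higher dimension. Its properties are given by functions
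\begin{equation}\label{eq:qc}
x\mapsto b(\theta+Rx),\qquad\text{with } R^*k\ne0\ \text{ for all }k\in\mathbb Z^m\setminus\{0\},
\end{equation}
where $b$ is defined on the torus $\mathbb T^m$, $\theta\in\mathbb T^m$ is a phase, and $R\in\R^{m\times2}$. A random medium has the same description, with $\mathbb T^m$ replaced by a probability space $Y$ and $\theta+Rx$ by an action $\tau_x\theta$. We treat the two cases together.

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain, and set $b_\e(x):=b(\tau_{x/\e}\theta)$. The fluid has depth $b_\e$ and occupies the set $\Omega\cap\{b_\e>0\}$. Its velocity is tangent to the boundary of this set and satisfies
\[
\partial_tu_\e+u_\e\cdot\nabla u_\e+\nabla p_\e=0,\qquad \Div(b_\e u_\e)=0.
\]
If $b>0$, these are the lake equations \cite{LOT}. If $b$ takes the values $0$ and $1$, they are the Euler equations in a porous medium. We assume that the circulation around each island, which is a conserved quantity, is zero.

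Let $a:=1/b$ on $\{b>0\}$ and $a:=0$ on $\{b=0\}$, and put $a_\e(x):=a(\tau_{x/\e}\theta)$. Introduce the potential vorticity $q_\e=b_\e^{-1}\curl u_\e$ and the stream function $\psi_\e$, with $b_\e u_\e=\nabla^\perp\psi_\e$. The latter takes values in
\[
V_\e:=\{\zeta\in H^1_0(\Omega):\ \nabla\zeta=0\text{ a.e. in }\{b_\e=0\}\},
\]
and the equations become
\begin{align}
&\partial_t(b_\e q_\e)+\Div(q_\e\nabla^\perp\psi_\e)=0\quad\text{in }(0,\infty)\times\Omega,\label{eq:transport}\\
&\int_\Omega a_\e\nabla\psi_\e\cdot\nabla\zeta\dd x=-\int_\Omega b_\e q_\e\zeta\dd x\quad\text{for all }\zeta\in V_\e.\label{eq:elliptic}
\end{align}
The problem is to show that, as $\e\to0^+$, solutions with bounded vorticity converge to those of the effective Euler system
\begin{equation}\label{eq:hom}
\bar b\,\partial_tq+\Div(q\nabla^\perp\psi)=0,\qquad \Div(\bar a\nabla\psi)=\bar b\,q,\qquad \psi|_{\partial\Omega}=0.
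\end{equation}
Here $\bar b$ is the mean depth and $\bar a$ is the constant positive definite matrix defined in \eqref{eq:abar} below.

We make the following hypotheses, in which $\lambda\in(0,1)$ is fixed.
\begin{enumerate}
\item[(H1)] (Ergodicity.) $(Y,\mu)$ is a standard probability space, and $(\tau_x)_{x\in\R^2}$ is a jointly measurable, measure-preserving, ergodic action of $\R^2$ on $Y$.
\item[(H2)] (Depth.) The function $b:Y\to\{0\}\cup[\lambda,1/\lambda]$ is measurable.
\item[(H3)] (Islands.) For a.e.\ $\theta$, the set $\{x:b(\tau_x\theta)=0\}$ has connected complement and is the union of a possibly empty family of islands $I_n$. These are closures of connected Lipschitz domains, with diameters at most $1/\lambda$ and mutual distances at least $3\lambda$. For every $n$ and every $\zeta\in H^1(\R^2)$, there is $\zeta_n\in H^1_0(I_n+B_\lambda)$ such that
\[
\nabla\zeta_n=\nabla\zeta\ \text{ a.e. in }I_n,\qquad \|\nabla\zeta_n\|_{L^2}\le\lambda^{-1}\|\nabla\zeta\|_{L^2(I_n)}.
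\]
\end{enumerate}
The last requirement holds, for small $\lambda$, if the islands are uniformly Lipschitz. We call the medium \emph{isotropic} if for every rotation $O$ there is an automorphism $S$ of $(Y,\mu)$ with $b\circ S=b$ and $S\tau_x=\tau_{Ox}S$.

Fix $M>0$, and let $X_M:=\{q_0\in L^\infty(\Omega):|q_0|\le M\}$. With the $L^2$ distance, this is a complete metric space. We consider solutions $(q_\e,\psi_\e)$ of \eqref{eq:transport}--\eqref{eq:elliptic}, in the sense of Definition~\ref{def:sol}, whose initial data $q_\e^0\in X_M$ satisfy
\begin{equation}\label{eq:data}
\lim_{\e\to0^+}\int_\Omega b_\e|q^0_\e-q_0|^2\dd x=0.
\end{equation}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}. There are a set $Y_0\subset Y$ of full measure and a set $\mathcal G\subset X_M$ with the following property. Let $\theta\in Y_0$ and $q_0\in\mathcal G$, assume \eqref{eq:data}, and let $(q,\psi)$ be the solution of \eqref{eq:hom} with datum $q_0$. Then, for every $T>0$,
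\begin{equation}\label{eq:conv}
\sup_{0\le t\le T}\int_\Omega b_\e|q_\e(t)-q(t)|^2\dd x\to0,\qquad \psi_\e\rightharpoonup\psi\ \text{ in }L^2(0,T;H^1_0(\Omega)).
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] if the medium is isotropic, then $\mathcal G=X_M$;
\item[(ii)] for every medium, $\mathcal G$ is a dense $G_\delta$ subset of $X_M$.
\end{enumerate}
\end{theorem}

\begin{remark}[On the scope of Theorem~\ref{thm:main}]\label{rmk:scope}
(i) We assume no Diophantine or mixing condition, no regularity of the depth, and no smallness of the volume fraction of the islands. In the case \eqref{eq:qc}, if $b$ is Borel and Riemann integrable, then $Y_0$ contains every phase at which the conditions in (H3) hold.

(ii) Part (i) of the theorem applies to depths that are functions of an isotropic ergodic Gaussian field, and to small disks centred at the points of a Mat\'ern hard-core process. Part (ii) applies, for instance, to small disks centred at the vertices of a Penrose tiling.

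(iii) For media that are not isotropic, we do not prove convergence for every datum, and we do not know whether it holds. Theorem~\ref{thm:smooth} gives an explicit sufficient condition on the datum.
\end{remark}

Mikeli\'c and Paoli \cite{MP} and Lions and Masmoudi \cite{LM} derived two-scale limit systems for the Euler equations in periodic porous media, in a different scaling. Bresch and G\'erard-Varet \cite{BG} studied lakes with periodic depth. Hillairet, Lacave, and Wu \cite{HLW} obtained an effective description of porous media with small volume fraction. The closest work to ours is that of Duerinckx and Gloria \cite{DG}. They identified the possible localization of vorticity as the obstruction, and proved homogenization results for periodic lakes and periodic porous media. Their argument combines criteria for unique ergodicity with extensions of the Rad\'o--Kneser--Choquet theorem. We follow them in viewing the islands as stiff inclusions for the stream function, but we use neither of those two tools. To the best of our knowledge, Theorem~\ref{thm:main} is the first result of this kind for random or quasi-crystalline media.

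Our method comes from the work of Ferreira, Fonseca, and Venkatraman \cite{FFV} on quasi-crystalline integral functionals. Using the cut-and-project two-scale convergence of \cite{BGZ}, they showed that a constant-coefficient differential constraint on an oscillating sequence becomes, in the limit, a lifted constraint on $\mathbb T^m$. The stochastic versions of two-scale convergence are due to \cite{BMW,ZP}. We apply this principle to the mass flux, to the velocity, and to the vorticity flux. The microscopic dynamics is then encoded in the statement that certain fields on $Y$ are curl-free, and we never need to follow a trajectory.

To describe the result, write $\av{\cdot}$ for the integral over $Y$, so that $\bar b=\av b$. Among the curl-free fields $G$ on $Y$ that have mean $\xi\in\R^2$ and vanish on $\{b=0\}$, let $G_\xi$ be the one that minimizes $\av{a|G|^2}$ (see Sections~\ref{sub:lift} and~\ref{sub:cell}). Define $\bar a$ by
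\begin{equation}\label{eq:abar}
\xi\cdot\bar a\eta:=\av{a\,G_\xi\cdot G_\eta}.
\end{equation}
For $\xi\ne0$, set
\[
\I_\xi:=\{f\in L^\infty(Y):\ fG_\xi\text{ is curl-free}\},\qquad m_\xi(f):=\frac{\av{f\,a|G_\xi|^2}}{\xi\cdot\bar a\xi}.
\]
The elements of $\I_\xi$ are the first integrals of the microscopic flow with mean flux $\xi^\perp$. We will see that a vorticity profile $f\in\I_\xi$ has mean flux $m_\xi(f)\xi^\perp$, whereas \eqref{eq:hom} predicts $\bar b^{-1}\av{bf}\xi^\perp$. The discrepancy is measured by
\begin{equation}\label{eq:c}
c(\xi):=\sup\big\{\,|m_\xi(f)-\bar b^{-1}\av{bf}|:\ f\in\I_\xi,\ \av{bf^2}\le1\big\},\qquad c(0):=0.
\end{equation}
This number depends only on the line $\R\xi$. We call the line \emph{resonant} if $c(\xi)>0$. It is known from linear transport that first integrals of the cell flow can prevent homogenization to a single equation \cite{E,HX}.

\begin{theorem}\label{thm:res}
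Assume {\rm(H1)--(H3)}. The function $c$ is bounded, and for every $\kappa>0$ only finitely many lines $\R\xi$ satisfy $c(\xi)\ge\kappa$. In particular, there are at most countably many resonant lines. If the medium is isotropic, there are none.
\end{theorem}

We prove Theorem~\ref{thm:res} in Section~\ref{sub:first}. It is analogous to the theorem of Pugh and Shub \cite{PS} on the ergodic elements of an ergodic action of $\R^k$. Here the role of the group structure is played by the div--curl identity on $Y$. We deduce Theorem~\ref{thm:main}(i) in Section~\ref{sec:hom}.

When resonant lines are present, their countability is not enough. The limit velocity is unknown, and it could align with a resonant direction on a set of positive measure. In Section~\ref{sec:resonant} we exclude this under a condition that involves only the solution of \eqref{eq:hom}. For $q_0\in C_c^\infty(\Omega)$ this solution $(q,\psi)$ is smooth, and we define
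\begin{equation}\label{eq:Gamma}
\Gamma(t,x,e):=\big(\partial_e\psi,\ \partial_t\partial_e\psi,\ \nabla\partial_e\psi\big)(t,x)\in\R^4,\qquad (t,x,e)\in\R\times\Omega\times\mathbb S^1,
\end{equation}
where $\partial_e=e\cdot\nabla$. We say that $q_0$ is \emph{non-resonant on $[0,T]$} if, at every zero $(t,x,e)$ of $\Gamma$ with $t\in[0,T]$ and $x\in\supp q(t)$, the differential of $\Gamma$ is invertible and $c(e^\perp)=0$.

\begin{theorem}\label{thm:smooth}
Assume {\rm(H1)--(H3)}, and let $T>0$ and $q_0\in C^\infty_c(\Omega)$.
\begin{enumerate}
\item[(i)] If $q_0\in X_M$ is non-resonant on $[0,T]$, then \eqref{eq:data} implies \eqref{eq:conv} for every $\theta\in Y_0$.
\item[(ii)] If $\int_\Omega q_0\dd x\ne0$, then there are $h_1,\dots,h_N\in C_c^\infty(\Omega)$ such that $q_0+\sum_is_ih_i$ is non-resonant on $[0,T]$ for a.e.\ $s$ in a neighbourhood of $0$ in $\R^N$.
\end{enumerate}
\end{theorem}

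\begin{remark}[On non-resonant data]
Away from stagnation points, the zeros of $\Gamma$ are the space-time critical points of the direction of the velocity. The velocity is therefore free to cross resonant directions. If $\bar a$ is a multiple of the identity, as for media with five-fold symmetry, then rotating the medium rotates the resonant lines and leaves \eqref{eq:hom} unchanged. In that case, a datum for which the relevant zeros of $\Gamma$ are nondegenerate is non-resonant for all but countably many orientations of the medium.
\end{remark}

\section{Notation and preliminaries}

We write $z^\perp:=(-z_2,z_1)$, $z\wedge z':=z^\perp\cdot z'$, and $\nabla^\perp\psi:=(\nabla\psi)^\perp$. The open disk of radius $r$ about the origin is $B_r$. Hypotheses (H1)--(H3) are in force throughout. The parameter $\e$ runs over an arbitrary sequence tending to zero, and subsequences are not relabelled.

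\subsection{Lifted differential constraints}\label{sub:lift}

\begin{definition}
A field $\Sigma\in L^2(Y;\R^2)$ is \emph{divergence-free} (respectively, \emph{curl-free}) if, for a.e.\ $y$, the field $x\mapsto\Sigma(\tau_xy)$ has zero divergence (respectively, zero curl) in the sense of distributions on $\R^2$.
\end{definition}

For $\rho\in C_c^\infty(\R^2)$ and a bounded measurable function $g$ on $Y$, set
\begin{equation}\label{eq:phi}
\varphi(y):=\int_{\R^2}\rho(z)g(\tau_{-z}y)\dd z,\qquad D\varphi(y):=\int_{\R^2}\nabla\rho(z)g(\tau_{-z}y)\dd z.
\end{equation}
Both functions are bounded. For every $y$, the map $x\mapsto\varphi(\tau_xy)$ is smooth, with gradient $D\varphi(\tau_xy)$. By the invariance of $\mu$,
\begin{equation}\label{eq:dual}
\av{\Sigma\cdot D\varphi}=\int_Yg(y)\Big(\int_{\R^2}\Sigma(\tau_zy)\cdot\nabla\rho(z)\dd z\Big)\dd\mu(y).
\end{equation}

Fix a sequence $(g_j)$ of bounded functions whose span is dense in $L^2(Y)$. Fix also a sequence $(\rho_i)\subset C_c^\infty(\R^2)$ such that, for each open disk $B$ with rational centre and radius, the $\rho_i$ supported in $B$ are dense in $H^1_0(B)$. Let $\mathcal D$ be the countable set of functions \eqref{eq:phi} built from the pairs $(\rho_i,g_j)$. By \eqref{eq:dual}, a field $\Sigma$ is divergence-free if and only if
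\begin{equation}\label{eq:divfree}
\av{\Sigma\cdot D\varphi}=0\quad\text{for all }\varphi\in\mathcal D.
\end{equation}
A field $G$ is curl-free if and only if $G^\perp$ is divergence-free. Both classes are therefore weakly closed in $L^2(Y;\R^2)$.

In the case \eqref{eq:qc}, we take the $g_j$ to be the sines and cosines. Then $\mathcal D$ consists of trigonometric polynomials, $D=R^*\nabla_y$, and we recover the $\mathcal A_{R^*}$-free fields of \cite{FFV} for $\mathcal A=\Div$ and $\mathcal A=\curl$.

The next identity expresses the orthogonality in Weyl's decomposition of $L^2(Y;\R^2)$; see \cite[Chapter~7]{JKO}.

\begin{lemma}[Div--curl identity]\label{lem:divcurl}
If $G$ and $G'$ are curl-free and $\Sigma$ is divergence-free, then
\[
\av{G\cdot\Sigma}=\av G\cdot\av\Sigma\qquad\text{and}\qquad\av{G\wedge G'}=\av G\wedge\av{G'}.
\]
\end{lemma}

Let $\mathcal B$ be the algebra generated by $1$, $b$, $\sqrt a$, the $g_j$, and the components of $D\varphi$ for $\varphi\in\mathcal D$. It contains $\sqrt b=b\sqrt a$ and the indicator function $1-ab$ of $\{b=0\}$. We define $Y_0$ as the set of those $\theta$ at which the conditions in (H3) hold and
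\begin{equation}\label{eq:typical}
g(\tau_{x/\e}\theta)\overset{*}{\rightharpoonup}\av g\quad\text{in }L^\infty(\R^2)\text{ as }\e\to0^+,\quad\text{for all }g\in\mathcal B.
\end{equation}
Since $\mathcal B$ has a countable spanning set, the ergodic theorem \cite[Chapter~7]{JKO} gives $\mu(Y_0)=1$.

In the case \eqref{eq:qc}, the convergence in \eqref{eq:typical} holds for every $\theta$ and every continuous $g$ \cite[Lemma~2.4]{BGZ}. Approximating from above and below, we extend it to Borel Riemann integrable $g$. This proves the assertion on phases in Remark~\ref{rmk:scope}(i).

\subsection{The heterogeneous and the effective systems}\label{sub:sol}

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq:transport}--\eqref{eq:elliptic} with datum $q^0_\e\in X_M$ is a pair $(q_\e,\psi_\e)$ with the following properties. We have $|q_\e|\le M$, and $t\mapsto b_\e q_\e(t)$ is weakly continuous in $L^2(\Omega)$ with initial value $b_\e q^0_\e$. Equation \eqref{eq:transport} holds in the sense of distributions. For every $t\ge0$, the function $\psi_\e(t)\in V_\e$ satisfies \eqref{eq:elliptic}, and
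\begin{equation}\label{eq:enstrophy}
\int_\Omega b_\e q_\e(t)^2\dd x\le\int_\Omega b_\e(q^0_\e)^2\dd x.
\end{equation}
\end{definition}

\begin{remark}[Existence]
Our results apply to any choice of solutions, and solutions always exist. Indeed, fix $\e$ and let $L:H^{-1}(\Omega)\to V_\e$ be the operator $b_\e q_\e\mapsto\psi_\e$ defined by \eqref{eq:elliptic}. Choose smooth positive functions $b^n\to b_\e$, boundedly and a.e. Choose also orthogonal projections $P_n$ of $H^1_0(\Omega)$ onto finite-dimensional subspaces of $C_c^\infty(\Omega)$, converging strongly to the identity. The system
\[
b^n\partial_tq^n+\nabla^\perp\psi^n\cdot\nabla q^n=0,\qquad\psi^n=P_nLP_n^*(b^nq^n),
\]
is solved globally by Picard iteration on the characteristics, and it preserves $\|q^n\|_{L^\infty}$ and $\int b^n(q^n)^2$. The functions $b^nq^n$ are bounded in $L^\infty$ and uniformly Lipschitz in time with values in $H^{-1}$. Along a subsequence, $\psi^n$ therefore converges strongly in $C([0,T];H_0^1)$ for every $T$, and $q^n$ converges weakly-$*$. The limit is a solution.
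\end{remark}

The substitution $x=\bar a^{1/2}x'$, together with constant rescalings of $t$ and $\psi$, turns \eqref{eq:hom} into the Euler equations in a smooth, bounded, simply connected domain. We may therefore use the following classical facts.
\begin{enumerate}
\item[(E1)] For $q_0\in X_M$, system \eqref{eq:hom} has a unique weakly continuous distributional solution with $q$ bounded. It belongs to $C([0,\infty);L^2(\Omega))$ and satisfies $|q|\le M$ and $\|q(t)\|_{L^2}=\|q_0\|_{L^2}$ \cite{Yu}.
\item[(E2)] For $q_0\in C_c^\infty(\Omega)$, the solution is smooth on $\R\times\overline\Omega$, and $q(t)=q_0\circ X_t^{-1}$ for a flow of area-preserving diffeomorphisms $X_t$ of $\overline\Omega$. If the datum depends smoothly on finitely many parameters, then so does the solution \cite{EM,Ka}.
\end{enumerate}

\section{Two-scale limits and resonant directions}

In this section we record the properties of two-scale convergence that we need, study the cell problem, and prove Theorem~\ref{thm:res}.

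Fix $\theta\in Y_0$ and a bounded open set $U\subset\R\times\R^2$. A \emph{test function} is a finite sum $\Phi$ of products $\zeta(t,x)g(y)$ with $\zeta\in C_c^\infty(U)$ and $g\in\mathcal B$. We write $\Phi^\e(t,x):=\Phi(t,x,\tau_{x/\e}\theta)$, and similarly $g^\e(x):=g(\tau_{x/\e}\theta)$.

\begin{definition}[Two-scale convergence]
A bounded sequence $(f_\e)\subset L^2(U)$ \emph{two-scale converges} to $f\in L^2(U\times Y)$, written $f_\e\ts f$, if $\int_Uf_\e\Phi^\e\to\int_U\av{f\Phi}$ for every test function $\Phi$.
\end{definition}

The following properties are known in closely related forms \cite{BGZ,FFV,ZP}. Part (d) is the lifting of differential constraints from \cite{FFV}.

\begin{proposition}\label{prop:2s}
Let $(f_\e)$ be a bounded sequence in $L^2(U)$, scalar or vector-valued.
\begin{enumerate}
\item[(a)] A subsequence two-scale converges.
\item[(b)] Let $f_\e\ts f$. Then $f_\e\rightharpoonup\av f$ in $L^2(U)$, $\|f\|_{L^2}\le\liminf\|f_\e\|_{L^2}$, and $g^\e f_\e\ts gf$ for $g\in\mathcal B$. If $|f_\e|\le M$, then $|f|\le M$.
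\item[(c)] Let $f_\e\ts f$ and $\|f_\e\|_{L^2}\to\|f\|_{L^2}$. If $(h_\e)$ is bounded in $L^\infty(U)$ and $h_\e\ts h$, then $h_\e f_\e\ts hf$.
\item[(d)] Let $f_\e\ts f$ be $\R^2$-valued, and suppose that $\Div f_\e=\partial_tk_\e+k'_\e$ with $(k_\e)$ and $(k'_\e)$ bounded in $L^2(U)$. Then $f(t,x,\cdot)$ is divergence-free for a.e.\ $(t,x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The test functions form an algebra that is dense in the separable space $L^2(U\times Y)$. By \eqref{eq:typical}, $\|\Phi^\e\|_{L^2}\to\|\Phi\|_{L^2}$. Hence $\limsup|\int_Uf_\e\Phi^\e|\le C\|\Phi\|_{L^2}$, and (a) follows from a diagonal argument and the Riesz representation theorem.

The first three claims in (b) follow from the definition and the same convergence of norms. For the last one, note that $|\Phi|$ is a uniform limit of polynomials in $\Phi$ without constant term. Thus $\|\Phi^\e\|_{L^1}\to\|\Phi\|_{L^1}$, and $|\int_U\av{f\Phi}|\le M\|\Phi\|_{L^1}$.

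In (c), expanding the square gives $\|f_\e-\Phi^\e\|_{L^2}\to\|f-\Phi\|_{L^2}$. Since $h_\e\Phi^\e\ts h\Phi$, it suffices to let $\Phi\to f$.

For (d), test the equation with $\e\zeta\varphi^\e$, where $\zeta\in C_c^\infty(U)$ and $\varphi\in\mathcal D$. This gives $\int_U\zeta f_\e\cdot(D\varphi)^\e=O(\e)$, so that $\int_U\zeta\av{f\cdot D\varphi}=0$. As $\mathcal D$ is countable, \eqref{eq:divfree} holds for a.e.\ $(t,x)$.
\end{proof}

\subsection{The cell problem}\label{sub:cell}

Let $\K\subset L^2(Y;\R^2)$ be the closed subspace of curl-free fields that vanish a.e.\ on $\{b=0\}$.

\begin{lemma}\label{lem:cell}
For every $\xi\in\R^2$, the functional $\av{a|G|^2}$ has a unique minimizer $G_\xi$ in $\{G\in\K:\av G=\xi\}$. The map $\xi\mapsto G_\xi$ is linear, the matrix $\bar a$ is symmetric and positive definite, and
\begin{equation}\label{eq:EL}
\av{a\,G_\xi\cdot G}=\bar a\xi\cdot\av G\quad\text{for all }G\in\K.
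\end{equation}
If $\Sigma$ is divergence-free and $b\Sigma$ is curl-free with mean $\xi$, then $b\Sigma=G_\xi$ and $\av\Sigma=\bar a\xi$.
\end{lemma}

\begin{proof}
We first show that the admissible set is nonempty. For the islands associated with $\theta$, choose $x_n\in I_n$ and set
\[
P(x):=x-\sum_n\big(1-\lambda^{-1}\dist(x,I_n)\big)_+(x-x_n).
\]
This map is Lipschitz and constant on each island, and $P(x)-x$ is bounded. The gradients of $\e\,\xi\cdot P(x/\e)$ are thus bounded, vanish a.e.\ on $\{b_\e=0\}$, and converge weakly to $\xi$. By Proposition~\ref{prop:2s}, any of their two-scale limits is admissible for a.e.\ $(t,x)$.

On $\K$, the form $\av{a\,G\cdot G'}$ is a scalar product equivalent to that of $L^2$. The minimizer is therefore the unique admissible field orthogonal, for this product, to all mean-zero elements of $\K$. Linearity follows, and so does \eqref{eq:EL}, because $G-G_{\av G}$ has mean zero. Moreover, $\xi\cdot\bar a\xi\ge\lambda\av{|G_\xi|^2}\ge\lambda|\xi|^2$.

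For the last claim, note that $b\Sigma\in\K$. For $G\in\K$, Lemma~\ref{lem:divcurl} gives $\av{ab\Sigma\cdot G}=\av{\Sigma\cdot G}=\av\Sigma\cdot\av G$. Hence $b\Sigma=G_\xi$, and comparison with \eqref{eq:EL} yields $\av\Sigma=\bar a\xi$.
\end{proof}

\subsection{First integrals of the cell flow}\label{sub:first}

We use two facts about planar maps \cite[Chapters~3 and~5]{AIM}. First, a nonconstant quasiregular map of a disk has the form $F\circ\chi$, with $\chi$ quasiconformal and $F$ holomorphic and nonconstant. Second, a quasiconformal map has positive Jacobian a.e., its inverse is quasiconformal, it preserves null sets, and composition with it preserves $H^1_{\rm loc}$ and obeys the chain rule.

\begin{lemma}\label{lem:chain}
Let $\xi\ne0$. Then $G_\xi\ne0$ a.e.\ on $\{b>0\}$. Moreover, if $f\in\I_\xi$ and $\beta:\R\to\R$ is continuous, then $\beta(f)\in\I_\xi$.
\end{lemma}

\begin{proof}
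We proceed in three steps.

\emph{Step 1. The equation for a realization.}
Fix $\rho=\rho_i$, and let $g$ be a bounded function that vanishes outside $\{y:b(\tau_zy)>0\text{ for a.e. }z\in\supp\rho\}$. The field $D\varphi$ in \eqref{eq:phi} is curl-free and has mean zero. By the invariance of $\mu$, it vanishes a.e.\ on $\{b=0\}$. Thus $\av{aG_\xi\cdot D\varphi}=0$ by \eqref{eq:EL}.

By \eqref{eq:dual}, it follows that for a.e.\ $y$ the field $(aG_\xi)(\tau_xy)$ has zero divergence in the connected open set $W:=\{x:b(\tau_xy)>0\}$. Fix such a $y$, outside a further null set, and write $a$ and $f$ also for the functions $a(\tau_xy)$ and $f(\tau_xy)$. There are $u,k\in H^1_{\rm loc}(\R^2)$ such that
\[
\nabla u=G_\xi(\tau_xy),\qquad \nabla k=f\nabla u,\qquad \Div(a\nabla u)=0\ \text{ in }W.
\]
The function $u$ is constant on each island. It is not constant in $W$, since $\nabla u$ has spatial mean $\xi$ by the ergodic theorem.

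\emph{Step 2. The fluid region.}
In any disk contained in $W$ there is a function $u^*$ with $\nabla u^*=a\nabla^\perp u$. The map $\Psi:=(u,u^*)$ has Jacobian $a|\nabla u|^2$ and is quasiregular. By the factorization above, the set of points near which $u$ is constant is both open and closed in $W$, hence empty. Consequently $\nabla u\ne0$ a.e.\ in $W$, which proves the first claim.

Moreover, every point of $W$ outside a set that is locally finite in $W$ has a neighbourhood that $\Psi$ maps quasiconformally onto a square. There we write $k=K\circ\Psi$ with $K\in H^1_{\rm loc}$, and obtain
\[
f\nabla u=(\partial_1K)(\Psi)\nabla u+(\partial_2K)(\Psi)\nabla u^*.
\]
The vectors $\nabla u$ and $\nabla u^*$ are orthogonal and nonzero a.e. Hence $K$ depends only on its first variable, and $f=K'(u)$. Therefore $\beta(f)\nabla u$ is the gradient of $K_\beta(u)$ in this neighbourhood, where $K_\beta$ is a primitive of $\beta(K')$. Since points have zero $H^1$ capacity, we conclude that
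\begin{equation}\label{eq:closed}
\int_{\R^2}\beta(f)\nabla u\wedge\nabla\zeta\dd x=0
\end{equation}
for all $\zeta\in C_c^\infty(W)$. By density, \eqref{eq:closed} holds for $\zeta\in H^1_0(W')$ whenever $W'\subset W$ is open and bounded.

\emph{Step 3. The islands.}
Let $\zeta\in C_c^\infty(I_n+B_\lambda)$, let $u_n$ be the value of $u$ on $I_n$, and set $\chi_\eta:=\min\{|u-u_n|/\eta,1\}$ for $\eta>0$. The function $\chi_\eta\zeta$ vanishes on the Lipschitz set $I_n$, so it belongs to $H^1_0((I_n+B_\lambda)\setminus I_n)$. As $\nabla u\wedge\nabla\chi_\eta=0$, Step~2 gives
\[
\int_{\R^2}\chi_\eta\,\beta(f)\nabla u\wedge\nabla\zeta\dd x=0.
\]
We let $\eta\to0$ and use that $\nabla u=0$ a.e.\ on $\{u=u_n\}$. This proves \eqref{eq:closed} for $\zeta$. By a partition of unity, \eqref{eq:closed} holds for all $\zeta\in C_c^\infty(\R^2)$, that is, $\beta(f)G_\xi$ is curl-free.
\end{proof}

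Set $J:=G_{(1,0)}\wedge G_{(0,1)}\in L^1(Y)$. By linearity, $G_\xi\wedge G_\eta=(\xi\wedge\eta)J$. Part (b) of the next proposition says that first integrals belonging to different directions are uncorrelated with respect to $J\dd\mu$. We do not need to know the sign of $J$.

\begin{proposition}\label{prop:ident}
Let $\xi\ne0$ and $f\in\I_\xi$.
\begin{enumerate}
\item[(a)] We have $\av{fG_\xi}=m_\xi(f)\,\xi$.
\item[(b)] If $\xi\wedge\eta\ne0$ and $g\in\I_\eta$, then $\av{fgJ}=m_\xi(f)\,m_\eta(g)$. In particular, $\av{fJ}=m_\xi(f)$.
\item[(c)] We have $|m_\xi(f)|\le|\bar a|\,\av{b|f|}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:divcurl}, $\av{fG_\xi}\wedge\xi=\av{fG_\xi\wedge G_\xi}=0$. Hence $\av{fG_\xi}=s\xi$ for some $s\in\R$. Taking $G=fG_\xi$ in \eqref{eq:EL} gives $s=m_\xi(f)$, which is (a).

Using Lemma~\ref{lem:divcurl} again, together with (a), we get
\[
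(\xi\wedge\eta)\av{fgJ}=\av{fG_\xi\wedge gG_\eta}=m_\xi(f)\,m_\eta(g)\,\xi\wedge\eta .
\]
This proves (b); the last assertion there is the case $g=1$.

For (c), we may assume that $f\ge0$, because $|f|\in\I_\xi$ by Lemma~\ref{lem:chain} and $|m_\xi(f)|\le m_\xi(|f|)$. By (a) and the Cauchy--Schwarz inequality,
\[
m_\xi(f)^2|\xi|^2=|\av{fG_\xi}|^2\le\av{fa|G_\xi|^2}\av{bf}=m_\xi(f)\,(\xi\cdot\bar a\xi)\av{bf}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Write $\delta_\xi(f):=m_\xi(f)-\bar b^{-1}\av{bf}$. This functional vanishes on constants. By Proposition~\ref{prop:ident}(c),
\begin{equation}\label{eq:L1}
|\delta_\xi(f)|\le C_0\av{b|f|}\quad\text{for }f\in\I_\xi,\qquad C_0:=|\bar a|+\bar b^{-1}.
\end{equation}
In particular, $c$ is bounded.

Suppose that $c(\xi_n)\ge\kappa$ for a sequence of pairwise non-parallel unit vectors. We may assume that $\xi_n\to\xi$ and that no $\xi_n$ is parallel to $\xi$. Choose $f_n\in\I_{\xi_n}$ with $\av{bf_n^2}\le1$ and $|\delta_{\xi_n}(f_n)|\ge\kappa/2$.

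Let $\tilde f_n$ be the truncation of $f_n$ at the levels $\pm\ell$, where $\ell:=4C_0/\kappa$. By Lemma~\ref{lem:chain}, $\tilde f_n\in\I_{\xi_n}$. Since $|f_n-\tilde f_n|\le f_n^2/\ell$, estimate \eqref{eq:L1} gives $|\delta_{\xi_n}(\tilde f_n)|\ge\kappa/4$. Thus the functions $h_n:=\tilde f_n-m_{\xi_n}(\tilde f_n)\in\I_{\xi_n}$ satisfy
\begin{equation}\label{eq:hn}
|h_n|\le2\ell,\qquad m_{\xi_n}(h_n)=0,\qquad|\av{bh_n}|\ge\kappa\bar b/4.
\end{equation}

Along a subsequence, $h_n\overset{*}{\rightharpoonup}h$ in $L^\infty(Y)$. As $G_{\xi_n}\to G_\xi$ in $L^2$, the curl-free fields $h_nG_{\xi_n}$ converge weakly to $hG_\xi$. Hence $h\in\I_\xi$. Proposition~\ref{prop:ident}(b) now gives $\av{h_nhJ}=0$ for every $n$, and therefore $\av{h^2J}=0$.

By Lemma~\ref{lem:chain}, $h^2\in\I_\xi$. Applying Proposition~\ref{prop:ident}(b) once more, we obtain
\[
\av{h^2a|G_\xi|^2}=(\xi\cdot\bar a\xi)\,m_\xi(h^2)=(\xi\cdot\bar a\xi)\av{h^2J}=0.
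\]
Since $G_\xi\ne0$ a.e.\ on $\{b>0\}$, it follows that $bh=0$. This contradicts \eqref{eq:hn}.

Finally, suppose that the medium is isotropic, and let $O$ and $S$ be as in the definition. The map $G\mapsto O^*G\circ S$ is a bijection of $\K$ that preserves $\av{a|G|^2}$, so $G_{O^*\xi}=O^*G_\xi\circ S$. Hence $f\mapsto f\circ S$ maps $\I_\xi$ onto $\I_{O^*\xi}$, and $c(O^*\xi)=c(\xi)$. Thus $c$ is constant on $\mathbb S^1$, and by the first part the constant is zero.
\end{proof}

\section{Homogenization}\label{sec:hom}

In this section we show that every limit of solutions solves \eqref{eq:hom} up to a defect carried by the resonant directions. We then prove Theorem~\ref{thm:main}(i). The phase $\theta\in Y_0$ is fixed. Taking $\zeta=\psi_\e$ in \eqref{eq:elliptic}, we obtain
\begin{equation}\label{eq:energy}
\sup_{\e}\ \sup_{t\ge0}\|\nabla\psi_\e(t)\|_{L^2(\Omega)}<\infty.
\end{equation}
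We begin by extending the velocity into the islands.

\begin{lemma}\label{lem:ext}
Let $\Omega'\Subset\Omega$ be open. For small $\e$, there are fields $\sigma_\e$, bounded in $L^\infty(0,\infty;L^2(\Omega';\R^2))$ uniformly in $\e$, such that $b_\e\sigma_\e=\nabla\psi_\e$ and $\Div\sigma_\e=b_\e q_\e$ in $\Omega'$.
\end{lemma}

\begin{proof}
For fixed $t$, the functional
\[
\Lambda(\zeta):=\int_\Omega\big(a_\e\nabla\psi_\e\cdot\nabla\zeta+b_\e q_\e\zeta\big)\dd x
\]
is bounded on $H^1_0(\Omega)$, uniformly in $t$ and $\e$, and it vanishes on $V_\e$. Let $\zeta\in C_c^\infty(\Omega')$. We apply (H3), after scaling, to each island $\e I_n$ that meets $\Omega'$, and add the resulting functions. Their supports are disjoint, and for small $\e$ they lie in $\Omega$. We obtain $\tilde\zeta\in H^1_0(\Omega)$ with $\zeta-\tilde\zeta\in V_\e$ and $\|\nabla\tilde\zeta\|_{L^2}\le\lambda^{-1}\|\nabla\zeta\|_{L^2(\{b_\e=0\})}$. Hence
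\[
|\Lambda(\zeta)|=|\Lambda(\tilde\zeta)|\le C\|\nabla\zeta\|_{L^2(\{b_\e=0\})}.
\]
By the Riesz representation theorem, the $L^2$ closure of $\{\mathbf 1_{\{b_\e=0\}}\nabla\zeta:\zeta\in C_c^\infty(\Omega')\}$ contains a unique field $s_\e$ with $\Lambda(\zeta)=-\int s_\e\cdot\nabla\zeta$. It satisfies $\|s_\e\|_{L^2}\le C$ and depends weakly continuously on $t$. We take $\sigma_\e:=a_\e\nabla\psi_\e+s_\e$.
\end{proof}

\begin{definition}[Relaxed solutions]\label{def:relaxed}
A weakly continuous map $q:[0,\infty)\to L^2(\Omega)$ with values in $X_M$ and $q(0)=q_0$ is a \emph{relaxed solution} if there are bounded measurable functions $d$ and $V\ge0$ such that
\begin{align}
&\bar b\,\partial_tq+\Div\big((q+d)\nabla^\perp\psi\big)=0\quad\text{in the sense of distributions},\label{eq:r1}\\
&|d|\le c(\nabla\psi)\,V^{1/2}\quad\text{a.e.},\label{eq:r2}\\
&\int_\Omega\big(\bar b\,q^2+V\big)(t)\dd x\le\bar b\int_\Omega q_0^2\dd x\quad\text{for a.e. }t.\label{eq:r3}
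\end{align}
Here $\psi(t)\in H^1_0(\Omega)$ is the solution of $\Div(\bar a\nabla\psi)=\bar bq$.
\end{definition}

By (E1), the solution of \eqref{eq:hom} is a relaxed solution with $d=V=0$.

\begin{proposition}\label{prop:limit}
Assume \eqref{eq:data} with $q_0\in X_M$. There are a subsequence and a relaxed solution $q$ with datum $q_0$ such that, for every $T>0$,
\[
b_\e q_\e\to\bar bq\ \text{ in }C([0,T];H^{-1}(\Omega)),\qquad\psi_\e\rightharpoonup\psi\ \text{ in }L^2(0,T;H^1_0(\Omega)).
\]
\end{proposition}

\begin{proof}
By a diagonal argument, it suffices to work in $U=(0,T)\times\Omega$. The functions $b_\e q_\e$ are uniformly bounded. By \eqref{eq:transport} and \eqref{eq:energy}, they are uniformly Lipschitz in time with values in $H^{-1}(\Omega)$. Using the Arzel\`a--Ascoli theorem and Proposition~\ref{prop:2s}, we pass to a subsequence along which the two stated convergences hold for some $q$ and $\psi$, and
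\[
q_\e\ts Q,\qquad\nabla\psi_\e\ts G.
\]
Then $|Q|\le M$, $\av{bQ}=\bar bq$, and $\av G=\nabla\psi$. The map $q$ is weakly continuous with values in $X_M$, and $q(0)=q_0$ by \eqref{eq:data} and \eqref{eq:typical}.

\emph{Step 1. The stream function.}
By Proposition~\ref{prop:2s}(d) applied to $\nabla^\perp\psi_\e$, the field $G(t,x,\cdot)$ is curl-free for a.e.\ $(t,x)$. Let $\Omega'\Subset\Omega$, and let $\Sigma$ be a two-scale limit in $(0,T)\times\Omega'$ of the fields $\sigma_\e$ of Lemma~\ref{lem:ext}. Then $\Sigma(t,x,\cdot)$ is divergence-free, $b\Sigma=G$, and $\Div\av\Sigma=\bar bq$. Since $\Omega'$ is arbitrary, Lemma~\ref{lem:cell} yields
\[
G(t,x,\cdot)=G_{\nabla\psi(t,x)},\qquad\Div(\bar a\nabla\psi)=\bar bq\quad\text{in }U.
\]

\emph{Step 2. The vorticity flux.}
We have $\sqrt{a_\e}\,\nabla\psi_\e\ts\sqrt a\,G$. The norms also converge, because
\[
\int_Ua_\e|\nabla\psi_\e|^2=-\int_Ub_\e q_\e\psi_\e\to-\int_U\bar bq\psi=\int_U\nabla\psi\cdot\bar a\nabla\psi=\int_U\av{a|G|^2}.
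\]
Proposition~\ref{prop:2s}(c) with $h_\e=\sqrt{b_\e}\,q_\e$ gives $q_\e\nabla\psi_\e\ts QG$. By \eqref{eq:transport} and Proposition~\ref{prop:2s}(d), the field $(QG^\perp)(t,x,\cdot)$ is divergence-free. In other words,
\[
Q(t,x,\cdot)\in\I_{\nabla\psi(t,x)}\quad\text{for a.e. }(t,x)\text{ with }\nabla\psi(t,x)\ne0.
\]

\emph{Step 3. The defect.}
Set $V:=\av{b(Q-q)^2}$. Set $d:=m_{\nabla\psi}(Q)-q$ where $\nabla\psi\ne0$, and $d:=0$ elsewhere. By Proposition~\ref{prop:ident}(a), the weak limit of $q_\e\nabla\psi_\e$ is $\av{QG}=(q+d)\nabla\psi$. This gives \eqref{eq:r1}. Where $\nabla\psi\ne0$, we have $d=\delta_{\nabla\psi}(Q-q)$, so \eqref{eq:r2} follows from \eqref{eq:c}.

Finally, $\bar bq^2+V=\av{bQ^2}$. We apply Proposition~\ref{prop:2s}(b) to $\sqrt{b_\e}\,q_\e$ on an arbitrary time interval, and use \eqref{eq:enstrophy} and \eqref{eq:data}. This gives \eqref{eq:r3}.
\end{proof}

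\begin{corollary}\label{cor:unique}
Let $q_0\in X_M$ and $T>0$. Suppose that every relaxed solution with datum $q_0$ coincides on $[0,T]$ with the solution $q$ of \eqref{eq:hom}. Then \eqref{eq:data} implies \eqref{eq:conv}.
\end{corollary}

\begin{proof}
The limit in Proposition~\ref{prop:limit} is unique on $[0,T]$, so the convergences there hold for the whole sequence. By \eqref{eq:enstrophy},
\[
\int_\Omega b_\e|q_\e(t)-q(t)|^2\le\int_\Omega b_\e(q_\e^0)^2-2\int_\Omega b_\e q_\e(t)q(t)+\int_\Omega b_\e q(t)^2.
\]
The set $q([0,T])$ is compact in $L^2(\Omega)$. Hence the right-hand side converges, uniformly in $t\in[0,T]$, to $\bar b(\|q_0\|_{L^2}^2-\|q(t)\|_{L^2}^2)$. This is zero by (E1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)}]
By Theorem~\ref{thm:res}, $c\equiv0$. Every relaxed solution therefore has $d=0$ and solves \eqref{eq:hom}. The conclusion follows from (E1) and Corollary~\ref{cor:unique}.
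\end{proof}

\section{The resonant case}\label{sec:resonant}

In this section we prove Theorem~\ref{thm:smooth} and Theorem~\ref{thm:main}(ii). We compare a relaxed solution with a smooth one by the relative entropy method \cite{Da}, and close the estimate as in Nagumo's uniqueness criterion \cite{Na}. The defect is controlled by the following observation. On the set where the velocity has a given direction, its transversal component vanishes, and so do the space and time derivatives of that component almost everywhere. The distance between the two solutions controls all of these quantities.

\begin{proposition}\label{prop:stab}
Let $\hat q_0\in C_c^\infty(\Omega)\cap X_M$ be non-resonant on $[0,T]$, and let $(\hat q,\hat\psi)$ be the corresponding solution of \eqref{eq:hom}. For every $\eta>0$ there is $r>0$ such that every relaxed solution $q$ with $\|q_0-\hat q_0\|_{L^2}<r$ satisfies
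\[
\sup_{0\le t\le T}\|q(t)-\hat q(t)\|_{L^2}\le\eta.
\]
\end{proposition}

\begin{proof}
The constants below may depend on $\hat q$, $M$, $T$, $\Omega$, and the medium, but not on the relaxed solution. Let $\Gamma$ be the map \eqref{eq:Gamma} associated with $\hat\psi$. Set $K_t:=\supp\hat q(t)$, $v:=\nabla^\perp\psi$, and $\hat v:=\nabla^\perp\hat\psi$. By elliptic regularity, $|v|\le C$.

\emph{Step 1. The relative entropy.}
Define
\[
H(t):=\bar b\Big(\|q_0\|^2_{L^2}+\|\hat q_0\|^2_{L^2}-2\int_\Omega q(t)\hat q(t)\dd x\Big).
\]
Then $H(0)=\bar b\|q_0-\hat q_0\|_{L^2}^2$, and \eqref{eq:r3} gives
\begin{equation}\label{eq:coercive}
\int_\Omega\big(\bar b\,|q-\hat q|^2+V\big)(t)\dd x\le H(t)\quad\text{for a.e. }t.
\end{equation}
By weak continuity, $\bar b\|q(t)-\hat q(t)\|_{L^2}^2\le H(t)$ for every $t$.

The difference $\chi:=\psi-\hat\psi$ vanishes on $\partial\Omega$ and satisfies
\[
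\Div(\bar a\nabla\chi)=\bar b(q-\hat q),\qquad\Div(\bar a\nabla\partial_t\chi)=-\Div\big((q-\hat q+d)v+\hat q(v-\hat v)\big).
\]
We use the $H^2$ estimate for the first equation and the energy estimate for the second. Since $c$ is bounded, \eqref{eq:r2} and \eqref{eq:coercive} give $\|d(t)\|_{L^2}\le CH(t)^{1/2}$. It follows that $\nabla\psi\in H^1((0,T)\times\Omega)$ and that
\begin{equation}\label{eq:Z}
Z:=|\nabla\chi|+|\partial_t\nabla\chi|+|\nabla^2\chi|\quad\text{satisfies}\quad\|Z(t)\|_{L^2}\le CH(t)^{1/2}\ \text{ for a.e. }t.
\end{equation}

Next, we test \eqref{eq:r1} with $\hat q$ and use the identity $\int_\Omega\hat q\,(v-\hat v)\cdot\nabla\hat q=0$. We find that $H$ is Lipschitz, with
\[
H'=-2\int_\Omega(q-\hat q)(v-\hat v)\cdot\nabla\hat q\dd x-2\int_\Omega d\,v\cdot\nabla\hat q\dd x.
\]
As $H$ is bounded, this yields
\begin{equation}\label{eq:Hprime}
|H'(t)|\le CH(t)+C\int_{K_t}c(\nabla\psi)V^{1/2}\dd x\le CH(t)^{1/2}.
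\end{equation}

\emph{Step 2. A consequence of non-resonance.}
We claim that for all $t_0\in[0,T)$ and $\kappa>0$ there is $t_1\in(t_0,T]$ such that
\begin{equation}\label{eq:claim}
(t-t_0)\,c(e^\perp)\le\kappa\,|\Gamma(t,x,e)|\quad\text{for all }t\in(t_0,t_1),\ x\in K_t,\ e\in\mathbb S^1.
\end{equation}
Otherwise, the inequality fails along a sequence $(t_n,x_n,e_n)\to(t_0,x,e)$ with $t_n>t_0$ and $x_n\in K_{t_n}$. Then $x\in K_{t_0}$, and $\Gamma(t_0,x,e)=0$ because $c$ is bounded.

The differential of $\Gamma$ at this point is invertible. Hence $|\Gamma(t_n,x_n,e_n)|\ge\gamma(t_n-t_0)$ for some $\gamma>0$ and all large $n$, and so $c(e_n^\perp)>\kappa\gamma$. By Theorem~\ref{thm:res}, these $e_n$ lie in a finite set, so $e_n=e$ for large $n$. This contradicts $c(e^\perp)=0$.

\emph{Step 3. The estimate of the defect.}
For each fixed $e\in\mathbb S^1$, the function $\partial_e\psi$ belongs to $H^1((0,T)\times\Omega)$. Its space-time gradient therefore vanishes a.e.\ on $\{\partial_e\psi=0\}$. Almost everywhere on this set,
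\[
\Gamma(\cdot,\cdot,e)=-(\partial_e\chi,\ \partial_t\partial_e\chi,\ \nabla\partial_e\chi),\qquad\text{so that}\qquad|\Gamma(\cdot,\cdot,e)|\le Z.
\]
By Theorem~\ref{thm:res}, the set $\{c(\nabla\psi)>0\}$ is covered by countably many of the sets $\{\partial_e\psi=0\}$. In view of \eqref{eq:claim},
\[
(t-t_0)\,c(\nabla\psi(t,x))\le\kappa Z(t,x)\quad\text{for a.e. }t\in(t_0,t_1)\text{ and a.e. }x\in K_t.
\]
We insert this in \eqref{eq:Hprime}, use \eqref{eq:coercive} and \eqref{eq:Z}, and fix $\kappa$ small enough. We obtain
\begin{equation}\label{eq:nagumo}
H'(t)\le\Big(C+\frac1{t-t_0}\Big)H(t)\quad\text{for a.e. }t\in(t_0,t_1),
\end{equation}
where $t_1$ depends on $t_0$ but not on the relaxed solution.

\emph{Step 4. Conclusion.}
Suppose that the proposition is false. Then there are relaxed solutions whose entropies satisfy $H_n(0)\to0$ and $\max_{[0,T]}H_n\ge\bar b\eta^2$. By \eqref{eq:Hprime}, a subsequence converges uniformly to a Lipschitz function $H\ge0$ with $H(0)=0$ and $H\not\equiv0$. Passing to the limit in the integrated inequalities, we see that $H$ satisfies $|H'|\le CH^{1/2}$, and \eqref{eq:nagumo} for every $t_0$.

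Let $t_0<T$ be the largest time such that $H=0$ on $[0,t_0]$. The first inequality gives $H(t)\le C(t-t_0)^2$ for $t\ge t_0$. By \eqref{eq:nagumo}, the nonnegative function $e^{-Ct}H(t)/(t-t_0)$ is nonincreasing on $(t_0,t_1)$, and it tends to zero as $t\downarrow t_0$. Hence $H=0$ on $[0,t_1]$, which contradicts the choice of $t_0$.
\end{proof}

It remains to show that non-resonant data are abundant. This is a statement about the Euler equations alone.

\begin{proposition}\label{prop:generic}
Let $T>0$, let $\mathcal E\subset\mathbb S^1$ be countable, and let $q_0\in C_c^\infty(\Omega)$ satisfy $\int_\Omega q_0\dd x\ne0$. There are $h_1,\dots,h_N\in C_c^\infty(\Omega)$ such that the following holds for a.e.\ small $s\in\R^N$. Let $q^s$ and $\Gamma^s$ be the solution of \eqref{eq:hom} and the map \eqref{eq:Gamma} for the datum $q_0+\sum_is_ih_i$. Then, at every zero $(t,x,e)$ of $\Gamma^s$ with $t\in[0,T]$ and $x\in\supp q^s(t)$, the differential of $\Gamma^s$ is invertible and $e\notin\mathcal E$.
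\end{proposition}

\begin{proof}
The change of variables in Section~\ref{sub:sol} acts on $t$, $x$, and $e$ separately by diffeomorphisms, and it multiplies $\Gamma$ by a smooth invertible matrix. We may thus assume that \eqref{eq:hom} reads
\[
\partial_tq+v\cdot\nabla q=0,\qquad v=\nabla^\perp\psi,\qquad\psi=\Delta^{-1}q,
\]
where $\Delta^{-1}$ is the inverse of the Dirichlet Laplacian. Let $(q,\psi)$ be the solution with datum $q_0$, and let $X_t$ be its flow.

Choose a connected collar $A=\{x\in\Omega:\dist(x,\partial\Omega)<r_0\}$ on which $q_0=0$, and an open disk $B\Subset A$. Set $K_0:=\supp q_0\cup\overline B$. Fix a compact set $K\subset\Omega$ whose interior contains $X_t(K_0)$ for all $t\in[0,T]$.

\emph{Step 1. Linearization.}
By (E2), the derivative of the solution in the direction of a perturbation $h(0)\in C_c^\infty(\Omega)$ of the datum solves
\begin{equation}\label{eq:lin}
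\partial_th+v\cdot\nabla h+\nabla^\perp\phi\cdot\nabla q=0,\qquad\phi=\Delta^{-1}h.
\end{equation}
This is a transport equation perturbed by an operator that is bounded on every space $H^k(\Omega)$. It can therefore be solved uniquely and smoothly, forward and backward, from any initial time. The solution $h$ is constant along the trajectories that start outside $\supp q_0$. Consequently, for a fixed $t$, every function in $C_c^\infty(X_t(B))$ arises as $h(t)$ from a smooth $h(0)$ supported in $K_0$. The corresponding variation of $\Gamma(t,x,e)$ is
\begin{equation}\label{eq:var}
(\partial_e\phi,\ \partial_t\partial_e\phi,\ \nabla\partial_e\phi)(t,x).
\end{equation}

\emph{Step 2. These variations span $\R^4$ at every $(t,x,e)$.}
Suppose that $(\alpha_0,\alpha_1,\alpha')\in\R\times\R\times\R^2$ is orthogonal to all the vectors \eqref{eq:var}. Let $\mathcal N(x,y)$ be the kernel of $\Delta^{-1}$, and set $g(y):=e\cdot\nabla_x\mathcal N(x,y)$ and $B':=X_t(B)\setminus\{x\}$. The functions $g$ and $\psi=\psi(t)$ are harmonic in the connected open set $X_t(A)\setminus\{x\}$. This set contains $B'$ and all points of $\Omega$ sufficiently close to $\partial\Omega$.

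We first take $h(t)=\Delta\phi_0$ with $\phi_0\in C_c^\infty(B')$, so that $\phi(t)=\phi_0$. Only the second entry of \eqref{eq:var} can be nonzero. Since $q(t)=0$ in $B'$, equation \eqref{eq:lin} shows that this entry equals
\[
-\int g\,v\cdot\nabla\Delta\phi_0=\int\Delta(v\cdot\nabla g)\,\phi_0=4\int\big(\partial_{11}\psi\,\partial_{12}g-\partial_{12}\psi\,\partial_{11}g\big)\phi_0.
\]
The expression in parentheses is $\operatorname{Im}(F_1'\overline{F_2'})$, where $F_1:=\partial_1\psi-i\partial_2\psi$ and $F_2:=\partial_1g-i\partial_2g$ are holomorphic. The function $F_2'$ is holomorphic in $\Omega\setminus\{x\}$ and has a pole at $x$, so its zeros are isolated.

Assume that $\alpha_1\ne0$. Then the meromorphic function $F_1'/F_2'$ is real in $B'$, and hence equals a real constant $\nu$. By analytic continuation, $\nabla\psi-\nu\nabla g$ is constant in $X_t(A)\setminus\{x\}$. Its flux through $\partial\Omega$ is therefore zero. The flux of $\nabla g$ is also zero, because that of $\nabla_y\mathcal N(x,\cdot)$ equals $1$ for every $x$. But the flux of $\nabla\psi$ is $\int_\Omega q(t)=\int_\Omega q_0\ne0$. This contradiction shows that $\alpha_1=0$.

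We now let $h(t)\in C_c^\infty(B')$ be arbitrary, and obtain
\[
(\alpha_0+\alpha'\cdot\nabla_x)(e\cdot\nabla_x)\mathcal N(x,y)=0
\]
for $y\in B'$. By harmonicity, this holds for all $y\in\Omega\setminus\{x\}$. Identify $\R^2$ with $\mathbb C$ and write $z=x-y$. Near $y=x$, the left-hand side is
\[
\frac1{2\pi}\operatorname{Re}\Big(\frac{\alpha_0e}{z}-\frac{\alpha'e}{z^2}\Big)+O(1).
\]
Hence $\alpha'=0$ and $\alpha_0=0$.

\emph{Step 3. Sard's theorem.}
By Steps~1 and~2 and compactness, there are smooth functions $h_1,\dots,h_N$ supported in $K_0$ such that $\partial_s\Gamma^s$ has rank $4$ at $s=0$ on $[0,T]\times K\times\mathbb S^1$. The same then holds on $\mathcal U\times\mathbb S^1\times\mathcal P$, where $\mathcal U$ is an open neighbourhood of $[0,T]\times K$ and $\mathcal P\subset\R^N$ is a small ball about $0$. Shrinking $\mathcal P$, we also have $\supp q^s(t)\subset K$ for $t\in[0,T]$ and $s\in\mathcal P$.

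The zero set of $(t,x,e,s)\mapsto\Gamma^s(t,x,e)$ in $\mathcal U\times\mathbb S^1\times\mathcal P$ is thus a smooth manifold of dimension $N$. By Sard's theorem, a.e.\ $s$ is a regular value of its projection onto $\mathcal P$. For such $s$, the differential of $\Gamma^s$ is invertible at each of its zeros in $\mathcal U\times\mathbb S^1$.

For fixed $e$, the zero set in $\mathcal U\times\mathcal P$ is a smooth manifold of dimension $N-1$, so its projection onto $\mathcal P$ is a null set. We discard these null sets for all $e\in\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $q_0$ be non-resonant on $[0,T]$. By Proposition~\ref{prop:stab} with $\hat q_0=q_0$, every relaxed solution with this datum coincides on $[0,T]$ with the solution of \eqref{eq:hom}. Part (i) then follows from Corollary~\ref{cor:unique}. Part (ii) is Proposition~\ref{prop:generic} with $\mathcal E=\{e\in\mathbb S^1:c(e^\perp)>0\}$, which is countable by Theorem~\ref{thm:res}.
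\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(ii)}]
For $n\ge1$, let $\mathcal S_n$ be the set of data in $C_c^\infty(\Omega)\cap X_M$ that are non-resonant on $[0,n]$. The functions $q_0\in C_c^\infty(\Omega)$ with $\max|q_0|<M$ and $\int_\Omega q_0\ne0$ are dense in $X_M$. By Theorem~\ref{thm:smooth}(ii), so is $\mathcal S_n$.

For $\hat q_0\in\mathcal S_n$, let $r_n(\hat q_0)$ be the radius given by Proposition~\ref{prop:stab} with $T=n$ and $\eta=1/n$. Define
\[
\mathcal G:=\bigcap_{n\ge1}\ \bigcup_{\hat q_0\in\mathcal S_n}\big\{q_0\in X_M:\ \|q_0-\hat q_0\|_{L^2}<r_n(\hat q_0)\big\}.
\]
By Baire's theorem, $\mathcal G$ is a dense $G_\delta$ subset of $X_M$. It does not depend on $\theta$.

If $q_0\in\mathcal G$, then for every $n$ any two relaxed solutions with datum $q_0$ are within $L^2$ distance $2/n$ of each other on $[0,n]$. They therefore coincide. The solution of \eqref{eq:hom} is one of them, and Corollary~\ref{cor:unique} completes the proof.
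\end{proof}

\end{document}
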